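# Determinants and permanents of 0–1 matrices take every value up to nearly the maximum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D_n$ be the largest determinant of an $n\times n$ matrix of zeros and ones. We prove that every integer of absolute value at most $D_n\exp(-C\log^2 n)$ is the determinant of such a matrix, where $C$ is an absolute constant. The number of distinct determinants is therefore $(\tfrac12+o(1))^n n^{n/2}$. The previous lower bound was $\Omega(2^n/n)$. This proves the conjecture, recorded by Vu, that the determinant of a random sign matrix has superexponential support. We also prove that every nonnegative integer up to $n!\exp(-C\log^2 n)$ is the permanent of an $n\times n$ matrix of zeros and ones.

## 1. Introduction

Call a matrix *binary* if its entries lie in $\{0,1\}$. Let $\mathcal D_n$ and $\mathcal P_n$ be the sets of determinants and of permanents of binary $n\times n$ matrices. Let $d_n$ and $p_n$ be the least positive integers missing from these sets, and put $D_n=\max\mathcal D_n$.

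Both sets increase with $n$, since we may append a diagonal block $(1)$. For $n\ge2$ we have $\mathcal D_n=-\mathcal D_n$. The largest permanent is $n!$, and Hadamard's inequality gives
$$D_n\le 2^{-n}(n+1)^{(n+1)/2}.\tag{1}$$
Logarithms are natural unless a base is shown.

### Previous results

The *determinant spectrum problem* asks which integers lie in $\mathcal D_n$. This set need not be an interval, as Metropolis and later Craigen [3] showed for $n=7$. Paseman proved $d_n=\Omega(1.618^n)$, and Živković [19] obtained bounds for small $n$. Tikhomirov's work on random matrices [16] implies $|\mathcal D_n|\ge(2-o(1))^n$. The best previous lower bound, for both $d_n$ and $|\mathcal D_n|$, is Shah's $\Omega(2^n/n)$; see [15], which also describes this history.

In 2025, Ingram and Razborov [10, Problem 2] asked for a proof that $|\mathcal D_n|=\Omega(2^n)$. Vu's survey [18, §6] records the conjecture that the determinant of a random $\pm1$ matrix has support of superexponential size, and remarks that "even this is not known".

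For permanents, Brualdi and Newman [2] proved in 1965 that $p_n>2^{n-1}$. Guterman and Taranin [7] improved this, showing in particular that $p_n>2^n$ for large $n$. A further improvement is reported by Guterman and Dryabin [6], whose full text I have not been able to consult. I know of no earlier superexponential lower bound for $p_n$ or $|\mathcal P_n|$.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for all $n\ge2$, the set $\mathcal D_n$ contains every integer $N$ with
$$|N|\le D_n\exp(-C\log^2n).$$

**Theorem 2.** There is an absolute constant $C$ such that, for all $n\ge2$, the set $\mathcal P_n$ contains every integer $N$ with
$$0\le N\le n!\exp(-C\log^2n).$$

Both theorems are optimal up to the factor $\exp(O(\log^2n))$. Theorem 1 compares with the true maximum $D_n$ and does not assume the Hadamard conjecture.

**Corollary 3.** As $n\to\infty$,
$$d_n^{1/n}\sim|\mathcal D_n|^{1/n}\sim\frac{\sqrt n}{2},\qquad p_n^{1/n}\sim|\mathcal P_n|^{1/n}\sim\frac ne .$$
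The determinant of an $n\times n$ matrix with entries $\pm1$ takes $(\tfrac12+o(1))^n n^{n/2}$ distinct values.

This settles the support conjecture in [18] and Problem 2 of [10].

### Method

We adapt the strategy of Rajagopal's work on the possible sizes of sumsets [13]. He combines a dense piece with a sparse piece and computes with a generating function that is multiplicative over disjoint unions. He then fills an interval by varying parameters on many scales. The finest parameter moves the count in steps of one, and each parameter covers the gaps left by the next.

Our dense piece is a rectangular binary matrix with nearly extremal minors. Our sparse piece has $O(\log n)$ extra rows and columns. It simulates a row with polynomially large entries, and those entries are the parameters.

For permanents the strategy applies directly, with the matching polynomial as the generating function (Section 3). For determinants, lattice rounding takes care of the intermediate scales (Section 4). The main difficulty is then to obtain a step of size one without losing much volume (Section 5). Varying one row of a matrix is also the starting point of [15], but a binary row can give at most $2^n$ values.

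## 2. Simulating large entries

Replacing weights by binary gadgets is a classical device; see Valiant [17]. We need a version that treats a whole row at once.

**Lemma 4.** Let $M=\binom Av$ be a square integer matrix with last row $v$, and let $j\ge0$ be an integer. Consider square matrices
$$M'=\begin{pmatrix}A&0\\ U&V\end{pmatrix}\qquad\text{with $U,V$ binary.}$$

(a) If the entries of $v$ lie in $[0,2^j]$, some such $M'$, of order larger than that of $M$ by at most $2j$, has $\operatorname{per}M'=\operatorname{per}M$.

(b) If the entries of $v$ lie in $[-2^j,2^j]$, some such $M'$, of order larger by at most $3(j+1)$, has $|\det M'|=|\det M|$.

*Proof.* (a) Write $v=u+2w$, where $u$ is binary and $w=\lfloor v/2\rfloor$ entrywise. Expansion along the last two columns gives
$$\operatorname{per}\begin{pmatrix}A&0&0\\u&1&1\\0&1&1\\w&1&0\end{pmatrix}=\operatorname{per}\binom Au+2\operatorname{per}\binom Aw=\operatorname{per}M .$$
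Repeat with the new last row. After $j$ steps it is binary.

(b) Write $v=u-2w$, where $u$ is binary and $w=-\lfloor v/2\rfloor$. Form
$$\begin{pmatrix}A&0&0&0\\u&1&1&0\\0&1&0&1\\0&0&1&1\\w&1&0&0\end{pmatrix}.$$
Call its last four rows $R_1,\dots,R_4$. Replace $R_1$ by $R_1+R_2-R_3-2R_4=(v,0,0,0)$. The result is block triangular with determinant $-\det M$, so the displayed matrix has that determinant too.

Repeat with the last row of the displayed matrix. After $j$ steps its entries lie in $\{-1,0,1\}$, and after one more step they lie in $\{0,1\}$. ∎

By transposition, the lemma also applies to a column.

## 3. Permanents

We use the linear case of the multiscale intermediate value lemma [13, Lemma 4.5].

**Lemma 5.** Let $w_0,\dots,w_h$ and $K_0,\dots,K_h$ be positive integers with $w_0=1$ and $w_{i+1}\le K_iw_i$ for $i<h$. Then the sums $\sum_i y_iw_i$, over integers $0\le y_i\le K_i$, fill an interval of integers.

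*Proof.* Inductively, the sums using indices at most $i$ fill $[0,\sum_{j\le i}K_jw_j]$. Successive translates of this interval by $w_{i+1}$ overlap. ∎

For a graph $G$ on $b$ vertices with $r_k$ matchings of size $k$, let
$$\mu(G;y)=\sum_k(-1)^kr_ky^{b-2k}.$$
This polynomial is multiplicative over disjoint unions. Define a linear functional on even polynomials by $\mathcal L(y^{2k})=k!$.

The *zero graph* of a binary matrix is the bipartite graph on its rows and columns whose edges are the zero entries. If a binary $c\times c$ matrix has zero graph $G$, then by inclusion–exclusion (see [14]) its permanent is
$$\sum_k(-1)^kr_k(c-k)!=\mathcal L(\mu(G;y)).\tag{2}$$

Let $\mu_b$ be the polynomial of the path on $b$ vertices. We have $\mu_0=1$, $\mu_1=y$ and $\mu_{b+1}=y\mu_b-\mu_{b-1}$. Hence $\mu_b(2\cos\theta)=\sin((b+1)\theta)/\sin\theta$. Summing the identity
$$2\sin\theta\,\sin((2c+1)\theta)=\cos(2c\theta)-\cos((2c+2)\theta)$$
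over $b-a\le c\le b+a$ gives
$$\mu_{2a}\mu_{2b}=\sum_{c=b-a}^{b+a}\mu_{2c}\qquad(0\le a\le b).\tag{3}$$

Put $u_c=\mathcal L(\mu_{2c})$. These are the straight ménage numbers, beginning with $u_0=1$, $u_1=u_2=0$, $u_3=1$. By (2), $u_c$ counts the permutations $\sigma$ of $\{1,\dots,c\}$ with $\sigma(i)\notin\{i-1,i\}$ for all $i$. For $c\ge3$, the cyclic shift $i\mapsto i+1$ is such a permutation.

M. Hall's theorem [9] says that a square binary matrix with nonzero permanent and at least $t$ ones in every row has permanent at least $t!$. Therefore
$$(c-2)!\le u_c\le c!\qquad(c\ge3).\tag{4}$$

**Proof of Theorem 2.** Let $m=2h\ge8$ be even. Let $A$ be the binary matrix with rows $1,\dots,m$ and columns $0,\dots,m$ whose zeros are at the positions $(i,i-1)$ and $(i,i)$. Its zero graph is a path on $2m+1$ vertices.

For $0\le i\le h$, let $Q_i$ be the permanent of $A$ with column $h-i$ deleted. This deletion leaves paths on $2(h-i)$ and $2(h+i)$ vertices. By (2) and (3),
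$$Q_i=\sum_{c=2i}^{m}u_c=w_i+\dots+w_h,$$
where $w_i=u_{2i}+u_{2i+1}$ for $i<h$ and $w_h=u_m$.

Put $K=m^5$. We have $w_0=w_1=1$, and for $1\le i<h$ the bounds (4) give
$$\frac{w_{i+1}}{w_i}\le\frac{2(2i+3)!}{(2i-1)!}\le2(m+1)^4\le K.$$

Choose integers $0\le y_i\le K$ for $i<h$, and $0\le y_h\le m^{11}$. Define
$$v_0=y_0,\qquad v_i=K+y_i-y_{i-1}\quad(1\le i\le h).$$
Then $0\le v_i\le m^{12}$. Append to $A$ the row with entry $v_i$ in column $h-i$ for each $i$, and zeros elsewhere. The resulting square matrix has permanent
$$\sum_{i=0}^hv_iQ_i=\sum_{i=0}^h(v_0+\dots+v_i)w_i=K\sum_{i=0}^hiw_i+\sum_{i=0}^hy_iw_i .$$

By Lemma 5, these values fill an interval. Its left endpoint is at most $KhQ_0\le m^6m!$. Its right endpoint is at least $m^{11}u_m\ge m^9m!$. By Lemma 4(a), every integer in
$$I_m=[m^6m!,\ m^9m!]$$
is the permanent of a binary matrix of order at most $m+24\log_2m+3$.

The intervals $I_m$ and $I_{m+2}$ overlap, because $m^9\ge(m+2)^7(m+1)$ for $m\ge8$. A nonnegative integer $N$ below $I_8$ is less than $8^{12}$, and is handled by applying Lemma 4(a) to the $1\times1$ matrix $(N)$. Thus, for even $m\ge8$,
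$$\{0,1,\dots,m!\}\subseteq\mathcal P_n\qquad\text{whenever }n\ge m+24\log_2m+3.$$

For large $n$, take the largest even $m\le n-24\log_2n-3$. Then
$$m!\ge n!\,n^{-(n-m)}\ge n!\exp(-O(\log^2n)).$$
Enlarging $C$ covers the remaining $n$. ∎

## 4. Determinants: completing a rectangular matrix

For a real $r\times n$ matrix $B$, put $\operatorname{vol}(B)=\sqrt{\det BB^{\mathsf T}}$. Appending a row multiplies the volume by the distance of that row from the previous row space. All norms are Euclidean.

Call an integer $r\times n$ matrix $B$

- *primitive* if it has rank $r$ modulo every prime;
- *cyclic* if it has rank $r$ over $\mathbb Q$ and rank at least $r-1$ modulo every prime.

By the Smith normal form, $B$ is primitive exactly when its rows extend to a basis of $\mathbb Z^n$. It is cyclic exactly when $\mathbb Z^r/B\mathbb Z^n$ is a finite cyclic group. The matrix with no rows counts as cyclic.

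**Proposition 6.** Fix $s\ge1$, and let $n$ be sufficiently large. Let $B$ be a cyclic binary $r\times n$ matrix with $n-s<r\le n$. Then every integer $N$ with $|N|\le\operatorname{vol}(B)$ is the determinant of a binary matrix of order $n+O_s(\log n)$.

*Proof.* We use the usual lattice rounding (compare [1]). If $a_1,\dots,a_q$ span a real subspace $V$, then from any vector $v$ we can subtract an integer combination of the $a_i$ to obtain a vector of norm at most
$$\operatorname{dist}(v,V)+\tfrac12\sum_i\|a_i\|.\tag{5}$$
To do this, express the projection of $v$ onto $V$ in terms of the $a_i$ and round the coefficients.

*Adding a column.* Choose $c\in\mathbb Z^r$ representing a generator of $\mathbb Z^r/B\mathbb Z^n$. Rounding against the columns of $B$, which span $\mathbb R^r$, we may assume $\|c\|\le\frac12n^{3/2}$.

The columns of $B'=(B\mid c)$ generate $\mathbb Z^r$, so $B'$ is primitive. By the Cauchy–Binet formula, $\operatorname{vol}(B')\ge\operatorname{vol}(B)$. The sum of its row norms is at most $n^{5/2}$. It needs $n+1-r$ more rows to become square, and $1\le n+1-r\le s$.

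*Adding all rows but the last.* Suppose the current matrix is primitive and lacks at least two rows. Let $\pi$ be the orthogonal projection onto the orthogonal complement of its row space. Then $\Lambda=\pi(\mathbb Z^{n+1})$ is a lattice of rank at least two, and $\pi$ identifies it with the quotient of $\mathbb Z^{n+1}$ by the row lattice. So appending $v$ preserves primitivity whenever $\pi(v)$ is a primitive vector of $\Lambda$.

The lattice $\Lambda$ is generated by vectors of norm at most one. Intersect it with the plane spanned by two independent such vectors. A planar lattice has a basis attaining its successive minima, so this intersection has a basis $b_1,b_2$ with both norms at most one.

Every vector $b_1+qb_2$ with $q\in\mathbb Z$ is primitive in $\Lambda$. For the least $q\ge0$ at which its norm is at least one, that norm is at most two. Lift this vector to $\mathbb Z^{n+1}$, round it against the current rows, and append it. The matrix stays primitive and its volume does not decrease.

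*Adding the last row.* When one row is missing, primitivity gives an integer row $v$ that makes the determinant equal to $N$. The current volume is at least $|N|$, so $v$ is at distance at most one from the row space. Round $v$ against the current rows and append it. The determinant is still $N$.

By (5), each appended row at most doubles the sum of the row norms. We have therefore built an integer matrix of order $n+1$ and determinant $N$, with entries bounded in absolute value by $2^sn^{5/2}$. Its nonbinary entries lie in one column and at most $s$ rows.

Apply Lemma 4(b) to that column. The remaining nonbinary entries lie in the same $s$ rows and obey the same bound. Now apply Lemma 4(b) to each of these rows. This gives a binary matrix of order $n+O_s(\log n)$ with determinant $\pm N$. Swap two rows if necessary. ∎

## 5. Determinants: a cyclic matrix of nearly maximal volume

**Proposition 7.** For all sufficiently large $n$, there is a cyclic binary $r\times n$ matrix $B$ with $n-250<r\le n$ and
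$$\operatorname{vol}(B)\ge D_n\exp(-66\log^2n).$$

We perturb a matrix of maximal determinant at random, discard a few rows, and replace all but boundedly many of them. The following lemma reduces each step to a short list of primes. It is a version of the "watch list" idea of Nguyen and Wood [11].

**Lemma 8.** Let $B$ be a cyclic binary $r\times n$ matrix with $r<n$. There is a set $W$ of at most $n^2$ primes with the following property. If $x\in\mathbb Z^n$ lies outside the row space of $B$ modulo each prime in $W$, then $\binom Bx$ is cyclic.

*Proof.* Take a nonzero $r\times r$ minor $\Delta$ of $B$, with $\Delta=1$ if $r=0$. Let $W$ consist of the prime divisors of $\Delta$ and one further prime $\ell_0$. Then $|W|\le1+\log_2r!\le n^2$.

Modulo a prime not dividing $\Delta$, the matrix $B$ already has rank $r$. Modulo a prime dividing $\Delta$, appending $x$ raises the rank to at least $r$. Modulo $\ell_0$, it raises the rank to $r+1$, so the rank over $\mathbb Q$ is also $r+1$. ∎

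**Proof of Proposition 7.** Throughout, $n$ is sufficiently large. Put
$$\lambda=\log n,\qquad \eta=e^{-24\lambda^2},\qquad m=\lfloor\sqrt n\rfloor,\qquad t=\lfloor n^{1/3}\rfloor,\qquad k=125 .$$

Let $A$ be a binary matrix with rows $a_1,\dots,a_n$ and determinant $D_n$. Form a random binary matrix $X$, with rows $x_1,\dots,x_n$, by flipping the entries of $A$ independently. Each entry of row $i$ is flipped with probability
$$\varepsilon_i=\begin{cases}\lambda^2/m,&i\le m,\\[2pt] \min\left\{\dfrac14,\ \dfrac{4\lambda}{n-i+1}\right\},&i>m.\end{cases}$$
All $\varepsilon_i$ are at most $1/4$, and
$$\sum_i\varepsilon_i\le\lambda^2+4\lambda(1+\lambda)\le6\lambda^2.$$

**Step 1. With probability at least $\eta/2$, we have $\det X\ge\eta D_n/2$.**

Let $c_i$ be the determinant of $A$ with row $i$ replaced by the all-ones vector $\mathbf 1$. Replacing that row by $\mathbf 1-a_i$ instead gives a binary matrix with determinant $c_i-D_n$. This is at least $-D_n$, so $c_i\ge0$.

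The rows of $X$ are independent, and $\mathbb Ex_i=(1-2\varepsilon_i)a_i+\varepsilon_i\mathbf 1$. By multilinearity,
$$\mathbb E\det X=\prod_i(1-2\varepsilon_i)\cdot\Big(D_n+\sum_i\frac{\varepsilon_i}{1-2\varepsilon_i}c_i\Big)\ge\eta D_n.$$
Here we used $1-2\varepsilon\ge e^{-4\varepsilon}$ for $0\le\varepsilon\le1/4$. Since $\det X\le D_n$ always holds, the claim follows.

**Step 2. With probability $1-o(\eta)$, deleting at most $41\lambda$ rows of $X$, none among the first $m$, leaves a cyclic matrix.**

Expose the rows in order. Accept a row if appending it to the previously accepted rows gives a cyclic matrix, and reject it otherwise.

Just before row $i$ is exposed, the accepted rows span a subspace of codimension at least $n-i+1$ modulo any prime. In a subspace of codimension $c$, some $c$ coordinates are determined by the others. So $x_i$ lies in such a subspace with probability at most $(1-\varepsilon_i)^c$. (This is Odlyzko's argument [12].) Lemma 8 now gives
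$$\mathbb P(\text{row $i$ is rejected}\mid x_1,\dots,x_{i-1})\le n^2e^{-\varepsilon_i(n-i+1)}.\tag{6}$$

The probability that one of the first $m$ rows is rejected is thus at most $n^3e^{-\lambda^2(n-m)/m}=o(\eta)$.

For rows with $i>m$ and $n-i+1\ge16\lambda$, the right side of (6) equals $n^{-2}$. The probability that at least $q=\lceil25\lambda\rceil$ of these rows are rejected is at most
$$\binom nq n^{-2q}\le n^{-q}\le e^{-25\lambda^2}=o(\eta).$$
There are at most $16\lambda$ other rows, which proves the claim.

**Step 3. Few columns have a small kernel.**

Let $X_0$ consist of the first $m$ rows of $X$. Write $X_0[S]$ for its restriction to a set $S$ of columns. We claim that the following holds with probability $1-o(\eta)$:

$(*)$ For every prime $\ell$ and every $S$ with $|S|\le t$, the kernel of $X_0[S]$ in $\mathbb F_\ell^S$ has dimension less than $k$.

Call a subspace of $\mathbb F_\ell^S$ *full* if no coordinate vanishes identically on it. If $(*)$ fails, replace $S$ by the union of the supports of the kernel vectors. This gives a set $S$ of size $\sigma\in[k,t]$ for which the kernel is full.

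Fix a set $S$ of such a size $\sigma$ and a prime $\ell$. Put $\varepsilon=\lambda^2/m$, and note that $\sigma\varepsilon\le1/2$ and $\sigma\le m/2$. Let $K_i\subseteq\mathbb F_\ell^S$ be the kernel of the first $i$ rows of $X_0[S]$, with $K_0=\mathbb F_\ell^S$. Let $E_i$ be the event that $K_{i-1}$ is full and $K_i=K_{i-1}$.

Condition on the first $i-1$ rows, and suppose $K_{i-1}$ is full. There are two cases.

- If $a_i[S]$ annihilates $K_{i-1}$, then flipping exactly one of its entries gives a row that does not, by fullness. This has probability $\sigma\varepsilon(1-\varepsilon)^{\sigma-1}\ge\sigma\varepsilon/2$.
- If $a_i[S]$ does not annihilate $K_{i-1}$, then flipping none of its entries gives $K_i\ne K_{i-1}$. This has probability $(1-\varepsilon)^\sigma\ge1/2$.

So the conditional probability of $E_i$ is always at most $1-\sigma\varepsilon/2$.

If $K_m$ is full, then all the $K_i$ are full. Their dimension drops at most $\sigma$ times, so at least $m-\sigma$ of the events $E_i$ occur. Hence
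$$\mathbb P(K_m\text{ is full})\le\binom m\sigma(1-\sigma\varepsilon/2)^{m-\sigma}\le n^\sigma e^{-\sigma\lambda^2/4}.$$

The kernel is full exactly when deleting any one column of $X_0[S]$ leaves its rank unchanged. This depends only on which minors vanish modulo $\ell$. All minors have absolute value at most $\sigma!$, so the event is the same for all primes $\ell>\sigma!$. It therefore suffices to consider at most $n^\sigma$ primes. There are at most $n^\sigma$ choices of $S$, so
$$\mathbb P\big((*)\text{ fails}\big)\le\sum_{\sigma\ge k}\big(n^3e^{-\lambda^2/4}\big)^\sigma\le2e^{-k\lambda^2/5}=2e^{-25\lambda^2}=o(\eta).$$

**Step 4. Replacing the discarded rows.**

The events in Steps 1–3 hold simultaneously with positive probability. Fix such an outcome, and let $B$ consist of the accepted rows. Then $B$ is cyclic, contains $X_0$, and has at least $n-41\lambda$ rows. Each discarded row has norm at most $\sqrt n$, so
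$$\operatorname{vol}(B)\ge\tfrac12\eta D_n\,n^{-41\lambda/2}.\tag{7}$$

*Claim.* Let $B$ be any cyclic binary $r\times n$ matrix that contains $X_0$ and has $n-r\ge2k$. Then one can append a binary row so that the matrix stays cyclic and its volume is multiplied by at least $1/(2\sqrt n)$.

To prove this, choose $\xi\in\{0,1\}^n$ uniformly at random, and fix a prime $\ell$. Let $Q$ be the quotient of $\mathbb F_\ell^n$ by the row space of $B$, so that $\dim Q\ge2k$. Let $g_j\in Q$ be the image of the $j$th standard basis vector.

If $|S|\le t$, then
$$Q/\langle g_j:j\notin S\rangle\cong\mathbb F_\ell^S/\operatorname{rowspace}(B[S]).$$
The dimension of this space is that of the kernel of $B[S]$, which is less than $k$ by $(*)$. So the $g_j$ with $j\notin S$ span a space of dimension greater than $k$. We can therefore greedily choose $T=\lfloor t/k\rfloor$ disjoint sets $J_1,\dots,J_T$, each indexing $k$ linearly independent vectors $g_j$.

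We now use a Fourier argument of Halász type ([8]; see also [5]). Let $\theta$ be a uniformly random linear functional on $Q$. For each $a$, the values $\theta(g_j)$ with $j\in J_a$ are independent and uniform in $\mathbb F_\ell$. Fourier inversion and Hölder's inequality give
$$
\begin{aligned}
\mathbb P\Big(\sum_j\xi_jg_j=0\Big)
&\le\mathbb E_\theta\prod_{j=1}^n\Big|\cos\frac{\pi\theta(g_j)}\ell\Big|\\
&\le\prod_{a=1}^T\Big(\mathbb E_\theta\prod_{j\in J_a}\Big|\cos\frac{\pi\theta(g_j)}\ell\Big|^T\Big)^{1/T}
=\Big(\frac1\ell\sum_{z=0}^{\ell-1}\Big|\cos\frac{\pi z}\ell\Big|^T\Big)^k .
\end{aligned}
$$
Since $|\cos\pi y|\le e^{-\pi^2y^2/2}$ for $|y|\le1/2$, the last average is at most
$$\frac1\ell+\int_{\mathbb R}e^{-\pi^2Ty^2/2}\,dy\le\frac1\ell+T^{-1/2}.$$

Let $W$ be the set of primes from Lemma 8. For $\alpha,\beta\ge0$ we have $\alpha+\beta\le\max\{5\alpha/4,\,5\beta\}$. So the probability that $\binom B\xi$ is not cyclic is at most
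$$\sum_{\ell\in W}\Big(\frac1\ell+T^{-1/2}\Big)^k\le\sum_{\ell\ge2}\Big(\frac5{4\ell}\Big)^{125}+n^2\big(5T^{-1/2}\big)^{125}<\frac14,$$
because $T$ has order $n^{1/3}$.

Next, take a real unit vector $\nu$ orthogonal to the rows of $B$. Some coordinate has $|\nu_j|\ge n^{-1/2}$. Whatever the other coordinates of $\xi$ are, at least one of the two values of $\xi_j$ gives $|\nu\cdot\xi|\ge1/(2\sqrt n)$. Thus, with probability at least $1/2$, the distance of $\xi$ from the real row space is at least $1/(2\sqrt n)$. Some $\xi$ has both required properties, which proves the claim.

Apply the claim until $n-r<2k=250$. This takes at most $41\lambda$ steps. By (7), the final volume is at least
$$\tfrac12e^{-24\lambda^2}D_n\,n^{-41\lambda/2}(2\sqrt n)^{-41\lambda}\ge D_ne^{-66\lambda^2}.\qquad∎$$

## 6. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1.** By Propositions 6 and 7, there is an absolute constant $C_0$ with the following property. For all large $m$, every integer $N$ with $|N|\le D_m\exp(-66\log^2m)$ is the determinant of a binary matrix of order at most $m+C_0\log m$.

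Given a large $n$, take $m=n-\lceil C_0\log n\rceil$. All these integers then lie in $\mathcal D_n$. Expansion along a row gives $D_j\le jD_{j-1}$, so
$$D_m\ge D_n\,n^{-(n-m)}\ge D_n\exp(-O(\log^2n)).$$
This proves the theorem for large $n$. Enlarging $C$ covers the remaining $n$. ∎

**Proof of Corollary 3.** The statement about permanents follows from Theorem 2, the bounds $p_n\le|\mathcal P_n|\le n!+1$, and Stirling's formula.

For determinants, Paley's construction gives a Hadamard matrix of order $q+1$ for every prime $q\equiv3\pmod4$. So equality holds in (1) when $n=q$. By the prime number theorem for progressions with its classical error term [4], there is such a prime $q\le n$ with $n-q=o(n/\log n)$. Since $D_n\ge D_q$, we obtain $D_n^{1/n}\sim\sqrt n/2$. Now use Theorem 1 and the bounds $d_n\le|\mathcal D_n|\le2D_n+1$.

Finally, changing signs of rows and columns makes the first row and column of a sign matrix equal to $\mathbf 1$. Subtracting the first row from the others shows that, for $n\ge3$, the determinants of $n\times n$ sign matrices form exactly the set $2^{n-1}\mathcal D_{n-1}$. Its size is $(\tfrac12+o(1))^nn^{n/2}$. ∎

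**What remains open.** I do not know whether the factor $\exp(C\log^2n)$ in Theorems 1 and 2 can be replaced by a power of $n$. Vu's stronger conjecture [18], that each nonzero value of the determinant of a random sign matrix has probability at most $n^{-(1/2+o(1))n}$, is not proved here.
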